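\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Osh}{\mathcal{O}^{\mathrm{sh}}}
\newcommand{\SA}{\mathscr{A}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Ba}{\mathbf{a}}
\newcommand{\Bp}{\mathbf{p}}
\newcommand{\ii}{\imath}
\newcommand{\jj}{\jmath}
\newcommand{\rx}{\mathrm{x}}
\newcommand{\ry}{\mathrm{y}}
\newcommand{\wt}{\operatorname{wt}}

\title[Truncations and monoidal categorification]{Truncations and monoidal
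categorification for shifted quantum affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every Cartan type, we determine exactly which simple representations in
category $\Osh$ descend to a given truncation of a shifted quantum affine
algebra. We prove the conjecture of Geiss--Hernandez--Leclerc that all cluster
monomials of their cluster algebra are classes of simple representations. We
deduce, again in every type, the conjecture of Hernandez--Zhang that this
cluster algebra is the Grothendieck ring of finite length representations.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a finite-dimensional complex simple Lie algebra $\g$, of any type, and a
number $q\in\BC^\times$ that is not a root of unity.

The shifted quantum affine algebras of Finkelberg and Tsymbaliuk \cite{FT} have
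distinguished quotients, the \emph{truncations}, which depend on a tuple $\Ba$
of polynomials. Hernandez \cite{H} defined a category $\Osh$ of representations
of the shifted algebras, with a fusion product. The main theorem of Hernandez
and Zhang \cite[Theorem 5.4]{HZ} gives a sufficient condition for a simple
module to descend to a truncation, and shows that fusion products of simple
modules have finite length. So the finite length modules with integral spectral
parameters have a Grothendieck ring $K$. Geiss, Hernandez and Leclerc
\cite{GHL1,GHL2} embedded a cluster algebra $\CA$ in a completion of $K$.

We strengthen the theorem of Hernandez and Zhang as follows. Let $G$ be the
simply connected, simply-laced group obtained by unfolding the Dynkin diagram
of $\g$.
\begin{enumerate}
\item We give a necessary and sufficient condition for descent. The simple
modules of the truncation $\Ba$ form a basis of the dual of a generalized
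Demazure module for $G$, and their highest $\ell$-weights are listed by an
explicit crystal recursion (Theorems \ref{thm:span} and \ref{thm:crystal}).
\item Every cluster monomial of $\CA$ is the class of a simple module
(Theorem \ref{thm:monomial}). This is the monoidal categorification conjecture
of \cite[Conjecture 9.16]{GHL1} and \cite{GHL2}.
\item We have $\CA=K\cong\BZ[G]\otimes K_0(\mathscr C_\BZ)$, where
$\mathscr C_\BZ$ is the integral category of finite-dimensional
$U_q(\hat\g)$-modules (Theorem \ref{thm:ring}). The first equality is
\cite[Conjecture 6.5]{HZ}.
\end{enumerate}

Statement (2) is recorded as open in \cite{GHL2}, even in simply-laced type. It
was known for $\mathfrak{sl}_2$ and for finite-dimensional modules \cite{GHL1}.
It was also known for the initial cluster variables, in rank two \cite{FH} and
in simply-laced type \cite{KLLPW}.

Statements (1) and (3) are new in types $B,C,F,G$. In simply-laced type they are
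known through shifted Yangians. The classification is due to
Kamnitzer--Tingley--Webster--Weekes--Yacobi \cite{KTWWY}, and the Demazure
formula to Gibson \cite{Gi}. The description by Bott--Samelson varieties and the
equality $\CA=K$ are due to Kamnitzer--Labelle--Leroux-Lapierre--Pinet--Weekes
\cite{KLLPW}, who use work of Francone--Leclerc \cite{FL}. Our geometric picture
is the unfolded version of theirs. The role of unfolding for truncations was
found by Nakajima--Weekes \cite{NW} and Varagnolo--Vasserot \cite{VV}. The latter
showed that the Grothendieck group of a truncation is a module over
$\mathrm{Lie}(G)$, computed it in type $B_2$, and proposed a conjectural crystal
rule. They left the module undetermined in general.

Our proofs use neither quiver Hecke algebras nor a shifted coproduct. They rest
on a locality property: the multiplicity of $\psi A^{-\nu}$ in the simple module
$L(\psi)$ depends only on the orders of $\psi$ at the points of the support of
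$\nu$. This can also be read from Negu\c t's residue formulas \cite{Ne}, and our
use of it is close to the limits of \cite{HJ} and the freezing operators of
\cite{FQ}. Locality lets us work in a half-line of spectral parameters and then
send its endpoint to infinity. Besides \cite{HZ}, the main outside inputs are
the Borel--Weil theorem for Bott--Samelson varieties \cite{LLM} and the
monoidal categorification theorem for finite-dimensional modules \cite{KKOP}.

We do not compare our crystal with the rule of \cite{VV} or with the Langlands
dual $q$-characters of \cite{H}. Nor do we address whether every real simple
module gives a cluster monomial.

The sections are arranged as follows.

Section \ref{sec:gen} recalls category $\Osh$ and the truncations, and sets up
the unfolding.

Section \ref{sec:loc} proves locality and its first consequences.

Section \ref{sec:descent} classifies the simple modules of a truncation.

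Section \ref{sec:cluster} proves that cluster monomials are simple classes.

Section \ref{sec:appli} determines the ring $K$ and extends the classification
to non-integral parameters.

\section{Generalities on category $\Osh$ and truncations}\label{sec:gen}

We keep the conventions of \cite[\S\S2--3]{HZ}. Thus $(c_{ij})_{i,j\in I}$ is
the Cartan matrix, $b_{ij}=d_ic_{ij}$ is symmetric, and $q_i=q^{d_i}$. We write
$r^\vee=\max d_i$, $h^\vee$ for the dual Coxeter number, and $i\mapsto\bar i$
for the involution of $I$ given by the longest Weyl group element.

\subsection{Representations}
A shifted quantum affine algebra is generated by the modes of series
$x_i^\pm(z)=\sum_n x^\pm_{i,n}z^n$ and $\phi_i^\pm(z)$. The logarithmic modes
$h_{i,s}$ of $\phi^\pm_i(z)$ satisfy
\begin{equation}\label{eq:hx}
[h_{i,s},x^\pm_{j,n}]=\pm\frac{[b_{ij}s]_q}{s}\,x^\pm_{j,n+s}.
\end{equation}
An \emph{$\ell$-weight} is an $I$-tuple of rational functions that are regular
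and nonzero at $0$. It is a constant times a Laurent monomial in the
$\Psi_{j,\zeta}=(1-\delta_{ij}\zeta z)_{i\in I}$, $\zeta\in\BC^\times$. The
simple objects $L(\psi)$ of $\Osh$ are indexed by their highest $\ell$-weights.
A module $M$ in $\Osh$ is the sum of the generalized eigenspaces $M_m$ of the
$\phi_i^\pm(z)$, and its $q$-character is $\sum_m(\dim M_m)\,m$. The
$q$-character determines the class of $M$ and is multiplicative for fusion
products \cite{H}. We write $\chi_\psi$ for the $q$-character of $L(\psi)$.

If $\Bp$ is a polynomial $\ell$-weight, then $L(\Bp)$ is one-dimensional. The
module $L(\Bp)\otimes M$ is the space $M$, on which $x_i^+(z)$ and
$\phi_i^\pm(z)$ are multiplied by $\Bp_i(z)$ and $x_i^-(z)$ is unchanged. We
also need the multiplicatively independent $\ell$-weights
\[
A_{j,\zeta}=\Big(q^{b_{ij}}\frac{1-z\zeta q^{-b_{ij}}}{1-z\zeta q^{b_{ij}}}
\Big)_{i\in I}.
\]
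The next lemma is standard; compare \cite{MY}.

\begin{lem}\label{lem:comp}
Let $X_n\colon M_m\to M_{m'}$ be the component of $x^\pm_{j,n}$, and suppose
that the span $W$ of the $X_n$ is nonzero. Then $X_n\mapsto X_{n+1}$ defines an
automorphism of $W$ with a single eigenvalue $\zeta$, and
$m'=mA_{j,\zeta}^{\pm1}$.
\end{lem}
\begin{proof}
The operator $\mathrm{ad}\,h_{j,1}$ has a single eigenvalue on
$\mathrm{Hom}(M_m,M_{m'})$. By \eqref{eq:hx}, a multiple of it induces the shift
on $W$. The shift is onto, so $\zeta\ne0$. By \eqref{eq:hx} again, the
eigenvalues of $h_{i,s}$ on $M_{m'}$ and $M_m$ differ by
$\pm[b_{ij}s]_q\zeta^s/s$. Together with the weights, this determines $m'/m$.
\end{proof}

We say that these components are \emph{located} at $(j,\zeta)$. Multiplying
$x_j^+(z)$ by $1-\eta z$ acts on $W$ invertibly if $\eta\neq\zeta$, and
nilpotently if $\eta=\zeta$. Every $\ell$-weight of $L(\psi)$ has the form
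$\psi A^{-\nu}=\psi\prod A_{j,\zeta}^{-\nu_{j,\zeta}}$, with
$\nu\colon I\times\BC^\times\to\BN$ finitely supported. We denote the
corresponding space by $L(\psi)_\nu$.

\subsection{Truncations}
For a polynomial $\ell$-weight $\Ba$, let $\SA_j^\Ba(z)$ be the series
$\SA_j^{\Ba,+}(z)$ of \cite[\S3.2]{HZ}. These are the unique power series in $z$
with constant term $1$, and coefficients in the Cartan subalgebra, such that
\begin{equation}\label{eq:GKLO}
\frac{\phi_i^+(z)}{\phi_i^+(0)}=\frac{\Ba_i(z)}{\Ba_i(0)}\cdot
\frac{\prod_{j:\,c_{ji}<0}\prod_{s=1}^{-c_{ji}}\SA^\Ba_j(zq_j^{c_{ji}+2s})}
{\SA^\Ba_i(z)\,\SA^\Ba_i(zq_i^2)}\qquad(i\in I).
\end{equation}
Put
\[
t_{j,\zeta}=\Psi_{j,\zeta}^{-1}\Psi_{j,\zeta q_j^2}^{-1}
\prod_{i:\,c_{ji}<0}\prod_{s=1}^{-c_{ji}}\Psi_{i,\zeta q_j^{c_{ji}+2s}}.
\]
By \eqref{eq:GKLO}, the eigenvalues of the $\SA_j^\Ba(z)$ on $M_m$ are
$\prod_\zeta(1-\zeta z)^{n_{j,\zeta}}$ if and only if
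$m=\Ba\prod t_{j,\zeta}^{n_{j,\zeta}}$ up to a constant.

A module \emph{descends to $\Ba$} if it factors through the simply connected
truncation with parameter $\Ba$. If a simple module does so, then a twist of it
by an invertible module also descends to the intermediate and adjoint
truncations \cite[Proposition 5.3]{HZ}. We use the following statements from
\cite[\S3.2, Propositions 5.2--5.3, Theorem 5.4]{HZ}.

\begin{theorem}[\cite{HZ}]\label{thm:HZ}\leavevmode
\begin{itemize}
\item[(i)] $L(\psi)$ descends to $\Ba$ if and only if every $\SA^\Ba_j(z)$ acts
on every $L(\psi)_\nu$ as a polynomial in $z$.
\item[(ii)] If $L(\psi)$ and $L(\psi')$ descend to $\Ba$ and $\Ba'$, their
fusion product descends to $\Ba\Ba'$, and $L(\Bp)\otimes L(\psi)$ descends to
$\Ba\Bp$.
\item[(iii)] $L(\Psi_{i,\zeta})$ descends to $\Psi_{i,\zeta}$, and
$L(\Psi_{i,\zeta}^{-1})$ descends to $\Psi_{\bar i,\zeta q^{r^\vee h^\vee}}$.
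Fusion products of simple modules have finite length.
\end{itemize}
\end{theorem}

\subsection{Integral $\ell$-weights and unfolding}
Choose $\epsilon_i\in\BZ/2$ with $\epsilon_i-\epsilon_j\equiv b_{ij}$ whenever
$c_{ij}<0$, and let $\Gamma_0=\{(i,p)\in I\times\BZ: p\equiv\epsilon_i\}$. This
is the vertex set of the quiver $\Gamma$ of \cite{HL}, whose arrows are
$(i,p)\to(j,p+b_{ij})$ for $b_{ij}\neq0$. We regard $(i,p)$ as the point
$(i,q^p)$ of $I\times\BC^\times$.

The \emph{colour} of $(i,p)$ is $(i,\,p\bmod 2d_i)$. Let $J$ be the set of
colours. The colours of $(i,p)$ and $(j,p')$ are adjacent, written
$\ii\sim\jj$, if $c_{ij}<0$ and $p'\equiv p+b_{ij}\bmod 2\min(d_i,d_j)$. Then
$J$ is the Dynkin diagram of $\g$ in types $ADE$. It has type
$A_{2n-1},D_{n+1},E_6,D_4$ when $\g$ has type $B_n,C_n,F_4,G_2$, respectively.
Let $G$ be the simply connected Chevalley group of type $J$. Let $w_0$ be the
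longest element of its Weyl group, and $N$ the length of $w_0$.

Call $p-d_i$ the \emph{position} of $(i,p)$. We identify $\Gamma_0$ with $\BZ$
by listing its elements by increasing position, breaking ties by a fixed order
on $I$. The number $1$ is given to the first element of positive position. Let
$\ii_k$ be the colour of $k$. By Fujita--Oh \cite{FO}, the elements with
position in an interval $(x,x+r^\vee h^\vee]$ spell a reduced word for $w_0$:
they are a compatible reading of a twisted Auslander--Reiten quiver. Hence
\begin{equation}\label{eq:reduced}
(\ii_{b+1},\dots,\ii_{b+N})\text{ is a reduced word for $w_0$ if }b\in N\BZ,
\qquad \ii_{k+2N}=\ii_k .
\end{equation}
Let $k^-<k<k^+$ be the neighbours of $k$ among the integers of colour $\ii_k$.
Let $k[\jj]$ be the largest $l\le k$ of colour $\jj$.

Fix $q^{1/2}$. For $k=(i,p)$, put $\Psi_k=q^{-p/2}\Psi_{i,q^p}$, where the
scalar multiplies the $i$th component only. Put
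\begin{equation}\label{eq:t}
t_k=\Psi_{k^-}^{-1}\Psi_k^{-1}\prod_{\jj\sim\ii_k}\Psi_{k[\jj]},\qquad
A_k=t_{k^+}/t_k,\qquad Y_k=\Psi_{k^-}/\Psi_k .
\end{equation}
For $\jj\sim\ii_k$, the vertex $k[\jj]$ is the unique $(j,p')$ of colour $\jj$
with $|p'-(p-d_i)|<d_j$. It follows that $t_k=t_{i,q^{p-2d_i}}$ up to a
constant, and that $A_k=A_{i,q^p}$. Also, $Y_k$ is the usual fundamental
$\ell$-weight $Y_{i,q^{p-d_i}}$. Products of the $Y_k$ are called
\emph{dominant}. They index the simple objects of $\mathscr C_\BZ$.

Let $\CM$ be the group freely generated by the $\Psi_k$. Let $\omega_\ii$ and
$\alpha_\ii$ be the fundamental weights and simple roots of $G$. We grade $\CM$
by $\wt\Psi_k=\omega_{\ii_k}$, so that $\wt t_k=-\alpha_{\ii_k}$.

\subsection{A ring of series}
Define $\kappa_j\in\mathbb Q$ by $2\sum_jb_{ij}\kappa_j=1$ for all $i$. The
\emph{depth} is the homomorphism $\delta\colon\CM\to\mathbb Q$ with
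$\delta(\Psi_{(i,p)})=\kappa_ip$. Then $\delta(A_k^{-1})=1$, so
$\delta(t_k)\to+\infty$ as $k\to-\infty$. Let $\CE$ be the ring of series
$\sum_{m\in\CM}c_mm$, $c_m\in\BZ$, with finitely many terms below any given
depth. It is a domain, complete for the filtration by depth. We write
$\CE_\Bbbk$ when the coefficients lie in a field $\Bbbk$.

For $b\in\BZ$, let $\CF_b\subset\CM$ be generated by the $\Psi_{b[\jj]}$,
$\jj\in J$. Let $\CM_b$ be generated by $\CF_b$ and the $\Psi_k$ with $k>b$. By
\eqref{eq:t}, $\CM_b$ is freely generated by the $\Psi_{b[\jj]}$ and the $t_k$
with $k>b$, and $\CM$ is obtained by freely adjoining the $t_k$ with $k\le b$.
Let
\[
\rho_b\colon\CE\to\CE
\]
be the projection that keeps the terms in $\CM_b$. Then $\rho_b\chi\to\chi$ as
$b\to-\infty$. On the subring of series in which the $t_k$ with $k\le b$ have
nonnegative exponents, $\rho_b$ is the ring homomorphism that sets these $t_k$
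to zero.

\section{Locality of $q$-characters}\label{sec:loc}

In this section we show that an $\ell$-weight space of $L(\psi)$ sees only a
finite part of $\psi$, and we draw two consequences.

\subsection{Locality}

\begin{prop}\label{prop:loc}
Suppose that $\psi'/\psi$ involves no $\Psi_{j,\zeta}$ with
$\nu_{j,\zeta}>0$. Then there is a linear isomorphism
$L(\psi)_\nu\cong L(\psi')_\nu$ that intertwines $\psi_i(z)^{-1}\phi^+_i(z)$
with $\psi'_i(z)^{-1}\phi^+_i(z)$ for all $i\in I$.
\end{prop}
\begin{proof}
By passing through a common multiple, we may assume that $\Bp=\psi'/\psi$ is
polynomial. The module $M=L(\Bp)\otimes L(\psi)$ is generated by its top vector,
because the $x_i^-(z)$ are unchanged. So $L(\psi')=M/M'$, where $M'$ is the
maximal proper submodule. It suffices to show that $M'$ meets $L(\psi)_\nu$
trivially.

Let $0\ne w\in L(\psi)_\nu$. As $L(\psi)$ is simple, some product of the
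untwisted $x^+_{j,n}$ sends $w$ to a nonzero top vector. Hence so does some
product of their components. By independence of the $A_{j,\zeta}$, these
components are located in the support of $\nu$. There multiplication by
$\Bp_j(z)$ is invertible, so each of them is a linear combination of components
of the twisted action. Submodules are stable under components. Thus
$w\notin M'$.
\end{proof}

By \eqref{eq:GKLO}, this isomorphism also intertwines the series $\SA_j(z)$,
for any truncation parameters, once each is divided by its eigenvalue on the top
vector.

For $\psi\in\CM$ and $S\subset\BZ$, let $\chi^S_\psi$ be the sum of the terms
$\psi A^{-\nu}$ of $\chi_\psi$ with $\nu$ supported on $S$. Proposition
\ref{prop:loc} gives
\begin{equation}\label{eq:loc}
m\,\chi^S_\psi=\chi^S_{m\psi}\quad\text{if $m\in\CM$ involves no $\Psi_k$ with
$k\in S$.}
\end{equation}

\subsection{Comparison with finite-dimensional modules}
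Fix $\psi\in\CM$ and $\ii\in J$. Going through the $k$ of colour $\ii$ in
increasing order, write one sign $+$ for each factor $\Psi_k$ of $\psi$ and one
sign $-$ for each factor $\Psi_k^{-1}$. Match signs as brackets, with $+$
opening and $-$ closing. The unmatched signs are $\varepsilon_\ii(\psi)$ minus
signs followed by $\varphi_\ii(\psi)$ plus signs. Put
\[
\tilde f_\ii\psi=\psi\,t_k,\qquad \tilde e_\ii\psi=\psi\,t_{l^+}^{-1},
\]
where $k$ carries the first unmatched $+$ and $l$ carries the last unmatched
$-$. The result is $0$ if there is no such sign. Each operator just flips the
chosen sign, so these are the usual operators of a monomial crystal. We have
$\varphi_\ii-\varepsilon_\ii=\langle\alpha_\ii^\vee,\wt\rangle$, and $\psi$ is
dominant exactly when all signs of all colours are matched. Put
$\sigma_k=t_k+t_{k^-}+t_{k^{--}}+\cdots\in\CE$.

\begin{lem}\label{lem:rank1}
Let $\psi\in\CM$.
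\begin{itemize}
\item[(i)] $\chi_\psi$ is $\psi$ times a power series in the $A_k^{-1}$,
$k\in\BZ$, and it lies in $\CE$.
\item[(ii)] If $\Psi_k$ has exponent $-n<0$ in $m\in\CM$, then the part of
$\chi_\psi$ supported on $mA_k^\BZ$ is a Laurent polynomial divisible by
$(1+A_k^{-1})^n$.
\item[(iii)] Let $S$ be the set of integers of colour $\ii$. Then
\[
\chi_\psi^S=\psi\prod_{(k,l)}\frac{\sigma_{l^+}-\sigma_k}{t_{l^+}}
\prod_l\frac{\sigma_{l^+}}{t_{l^+}} .
\]
The first product runs over the matched pairs, with $+$ at $k$ and $-$ at $l$.
The second runs over the unmatched minus signs.
\end{itemize}
\end{lem}
\begin{proof}
For each colour $\jj$, multiply $\psi$ by
$\Psi_b^{\varepsilon_\jj(\psi)}\Psi_c^{-\varphi_\jj(\psi)}$, with $b\ll0\ll c$
of colour $\jj$. The result $\psi'$ is dominant, and it agrees with $\psi$ on
any finite set prescribed in advance. By Proposition \ref{prop:loc}, the
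multiplicities for $\nu$ supported on that set can be computed in the
finite-dimensional module $L(\psi')$.

By \cite{FM}, we have $\chi_{\psi'}\in\psi'\BZ[A_k^{-1}]_{k\in\BZ}$. This gives
(i), since weight spaces in $\Osh$ are finite-dimensional.

Let $k=(i,p)$. Again by \cite{FM}, $\chi_{\psi'}$ is a polynomial in the
$Y_l(1+A_l^{-1})$ with $l$ over the node $i$ and the $Y_l^{\pm1}$ with $l$ over
the other nodes. All of these lie in the ring generated by $\Psi_k$,
$\Psi_k^{-1}(1+A_k^{-1})$ and the $\Psi_l^{\pm1}$ with $l\ne k$. Since $A_k$ does
not involve $\Psi_k$, this gives (ii).

The terms of $\chi_{\psi'}$ with $\nu$ supported over one node are given by a
simple $U_{q_i}(\widehat{\mathfrak{sl}}_2)$-module. A matched pair $(k,l)$ of
$\psi'$ defines the string $\Psi_k/\Psi_l=Y_{k^+}\cdots Y_l$. Any two such
strings are nested or separated, so they are in general position. By \cite{CP},
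$\chi^S_{\psi'}/\psi'$ is therefore the product of the factors
\[
1+A_l^{-1}+A_l^{-1}A_{l^-}^{-1}+\dots+A_l^{-1}\cdots A_{k^+}^{-1}
=(\sigma_{l^+}-\sigma_k)/t_{l^+}.
\]
For a pair $(k,c)$, every nonconstant term involves $A_c^{-1}$. For a pair
$(b,l)$, the factor tends to $\sigma_{l^+}/t_{l^+}$ as $b\to-\infty$. This gives
(iii).
\end{proof}

Let $K\subset\CE$ be the $\BZ$-span of the $\chi_\psi$, $\psi\in\CM$. It is a
ring by Theorem \ref{thm:HZ}(iii). The ring
$K_0(\mathcal O^{\mathrm{sh,f}}_\BZ)$ of \cite[\S6.2]{HZ} is obtained from $K$ by
extending scalars to a group ring of constant $\ell$-weights. We omit these
scalars, both here and for the cluster algebra.

Write $\chi^{>b}_\psi$ for $\chi^S_\psi$ when $S=\{k:k>b\}$. From
$A_k^{-1}=t_k/t_{k^+}$ we get, for $\psi\in\CM_b$,
\begin{equation}\label{eq:rho}
\rho_b\chi_\psi=\chi_\psi^{>b},\qquad
\rho_b\chi_{\psi t_{k_1}\cdots t_{k_n}}=0\quad(n\ge1,\ k_1,\dots,k_n\le b).
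\end{equation}
For the first equality, consider the exponent of $t_k$ for the least $k$ in the
support of $\nu$. For the second, note that no $A_l^{-1}$ lowers the total
degree in the $t_k$ with $k\le b$.

\subsection{Restriction to a set of spectral parameters}
Each $\chi^S_m$ equals $m$ plus terms of greater depth. So, for fixed $S$, every
element of $\CE$ is uniquely a convergent sum $\sum_m c_m\chi^S_m$.

\begin{lem}\label{lem:res}
Write $\chi_\psi=\sum_mc_m\chi^S_m$, and suppose that $c_m\ne0$. Then there is a
product $\Bp$ of elements $\Psi_k$ with $k\notin S$ such that $L(m\Bp)$ is a
subquotient of $L(\Bp)\otimes L(\psi)$.
\end{lem}
\begin{proof}
The sum of the $\ell$-weight spaces of $L(\psi)$ of depth at most $\delta(m)$ is
finite-dimensional and stable under the $x^+_{j,n}$. By Lemma \ref{lem:comp}, we
can choose $\Bp$ so that, on this subspace of $M=L(\Bp)\otimes L(\psi)$, all
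components of the $x^+_{j,n}$ located outside $S$ vanish.

Let $L(m'\Bp)$ be a subquotient of $M$. Each of its nonzero $\ell$-weight spaces
is joined to the top by a nonzero product of components. So if
$L(m'\Bp)_\nu\ne0$ and $\delta(m'A^{-\nu})\le\delta(m)$, then $\nu$ is supported
on $S$. By \eqref{eq:loc}, $\Bp^{-1}\chi_{m'\Bp}$ and $\chi^S_{m'}$ agree in
depth at most $\delta(m)$. Since
$\Bp\chi_\psi=\sum_{m'}[M:L(m'\Bp)]\,\chi_{m'\Bp}$, we obtain
$c_m=[M:L(m\Bp)]$.
\end{proof}

\section{Bott--Samelson varieties and descent to truncations}\label{sec:descent}

In this section $\Ba=\prod_k\Psi_k^{a_k}\in\CM$, with all $a_k\ge0$. Let
$\CB(\Ba)$ be the set of $\psi\in\CM$ such that $L(\psi)$ descends to $\Ba$. Let
$K(\Ba)\subset\CE_\BC$ be the complex span of the corresponding $\chi_\psi$. By
Theorem \ref{thm:HZ}, every $\psi\in\CM$ lies in some $\CB(\Ba)$, and
$K(\Ba)K(\Ba')\subset K(\Ba\Ba')$.

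\subsection{Matrix coefficients}
Let $U,U^-\subset G$ be opposite maximal unipotent subgroups, $B\supset U$ the
Borel subgroup, and $P_\ii\supset B$ the minimal parabolic subgroups. In the
subgroup $SL_2$ attached to $\ii$, put $\rx_\ii(t)=\exp(te_\ii)$,
$\ry_\ii(t)=\exp(tf_\ii)$ and
$\bar s_\ii=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let
$V_\ii$ be the fundamental module, with highest weight vector $v_\ii$. Define
elements of $G(\CE)$ by
\[
u_k=\cdots\ry_{\ii_{k-1}}(t_{k-1})\,\ry_{\ii_k}(t_k),\qquad
h_k=\prod_{\jj\in J}\alpha_\jj^\vee(\Psi_{k[\jj]}),\qquad g_k=u_kh_k .
\]
The infinite product converges since $\delta(t_l)\to+\infty$. For $\ii=\ii_k$,
equation \eqref{eq:t} gives $\alpha_\ii(h_{k-1})t_k=Y_k$. Hence
\begin{equation}\label{eq:step}
g_{k-1}^{-1}g_k=\ry_\ii(Y_k)\,\alpha^\vee_\ii(Y_k^{-1})
=\rx_\ii(Y_k^{-1})\,\bar s_\ii\,\rx_\ii(Y_k)\in U\bar s_\ii U .
\end{equation}

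Consider the power series in the $t_k$
\[
w_\Ba=\bigotimes_k(u_kv_{\ii_k})^{\otimes a_k}
=\Ba^{-1}\bigotimes_k(g_kv_{\ii_k})^{\otimes a_k}.
\]
Let $D(\Ba)\subset\bigotimes_kV_{\ii_k}^{\otimes a_k}$ be the span of its
coefficients, and put
\[
R(\Ba)=\{\Ba\,\xi(w_\Ba):\xi\in D(\Ba)^*\}\subset\CE_\BC .
\]
Then $R(\Ba)\cong D(\Ba)^*$, and $R(\Ba\Ba')$ is spanned by $R(\Ba)R(\Ba')$.

Suppose that $\Ba$ is supported on $(b,c]$. The Bott--Samelson variety $Z$ is
the quotient of $P=P_{\ii_{b+1}}\times\dots\times P_{\ii_c}$ by the action
$p\cdot\beta=(p_{b+1}\beta_{b+1},\,\beta_{b+1}^{-1}p_{b+2}\beta_{b+2},\dots)$ of
$B^{c-b}$. The points with $p_k=\ry_{\ii_k}(t_k)$ form a dense cell $Z^\circ$.
So the span $D_b(\Ba)$ of the coefficients of $\rho_bw_\Ba$ is also the span of
the vectors
$w(p)=\bigotimes_k(p_{b+1}\cdots p_kv_{\ii_k})^{\otimes a_k}$, $p\in P$. This is
a \emph{generalized Demazure module}. Let
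$\mathsf D_\ii(f)=(f-e^{-\alpha_\ii}s_\ii f)/(1-e^{-\alpha_\ii})$ be the Demazure
operator. The following theorem holds for arbitrary words.

\begin{theorem}[\cite{LLM}]\label{thm:LLM}
Every regular function $f$ on $P$ satisfying
$f(p\cdot\beta)=f(p)\prod_k\omega_{\ii_k}(\beta_k)^{a_k}$ has the form
$p\mapsto\xi(w(p))$ with $\xi\in D_b(\Ba)^*$. The character of $D_b(\Ba)$ is
\begin{equation}\label{eq:Dem}
\mathsf D_{\ii_{b+1}}\Big(e^{a_{b+1}\omega_{\ii_{b+1}}}\,
\mathsf D_{\ii_{b+2}}\big(\cdots\mathsf D_{\ii_c}(e^{a_c\omega_{\ii_c}})
\cdots\big)\Big).
\end{equation}
\end{theorem}

The space $D_b(\Ba)$ is stable under $P_{\ii_{b+1}}$. It grows as $b$ decreases,
so it equals $D(\Ba)$ for $b\ll0$. Hence $D(\Ba)$ is a $G$-module, and
$D(\Psi_k)=V_{\ii_k}$. We let $\mathrm{Lie}(G)$ act on $R(\Ba)$ through the
anti-involution that exchanges $e_\ii$ and $f_\ii$. Then the weights of $R(\Ba)$
are given by $\wt$, and the raising operators are
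$E_\ii\colon\xi\mapsto\xi\circ f_\ii$.

We have $w_\Ba=u_b\,\rho_bw_\Ba$. So for $\chi\in R(\Ba)$ and $k\le b$ of colour
$\ii$,
\begin{equation}\label{eq:E}
\text{the part of $\chi$ supported on $t_k\CM_b$ is }\ t_k\,\rho_b(E_\ii\chi).
\end{equation}
In particular, the coefficient of $m$ in $E_\ii\chi$ is the coefficient of
$t_km$ in $\chi$, for all $k\ll0$ of colour $\ii$. Thus $E_\ii$ does not depend
on $\Ba$. It is a derivation, because $f_\ii$ acts on tensor products as one.

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
We have $K(\Ba)\subset R(\Ba)$.
\end{prop}
\begin{proof}
Let $\psi\in\CB(\Ba)$. All eigenvalues of the $\SA_j^\Ba(z)$ on $L(\psi)$ are
polynomials. So $\chi_\psi=\Ba F$, where $F$ is a power series in the $t_k$. By
Lemma \ref{lem:rank1}(i), $F$ is homogeneous and involves only the $t_k$ with
$k\le c$, for some large $c$. Take $b\ll0$. The polynomial $F_b=\rho_bF$ defines
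a section over $Z^\circ$ of the line bundle of Theorem \ref{thm:LLM}, that is, an
equivariant rational function $f$ on $P$. We show that $f$ is regular.

The complement of $Z^\circ$ is the union of irreducible locally closed
hypersurfaces $Z_k$, $b<k\le c$. On $Z_k$ we have $p_l=\ry_{\ii_l}(t_l)$ for
$l<k$ and $p_k=\bar s_{\ii_k}$, while the later entries are arbitrary. Since $Z$
is smooth, it suffices to treat the generic point of each $Z_k$.

Put $\ii=\ii_k$ and $s_\eta=\rx_\ii(\eta)\bar s_\ii$. Define $p'\in P$ by
\[
p'_k=s_\eta,\qquad p'_{k^+}=s_\eta^{-1}\ry_\ii(t_{k^+}),\qquad
p'_l=\ry_{\ii_l}(t_l)\ \text{ otherwise},
\]
omitting the entry $k^+$ if $k^+>c$. This is an open chart of $Z$ in which $Z_k$
is given by $\eta=0$. Put
$\beta=\rx_\ii(\eta^{-1})\alpha^\vee_\ii(\eta^{-1})\in B$. Then
\[
\ry_\ii(\eta^{-1})=s_\eta\beta,\qquad
\beta\,\ry_\ii(t-\eta^{-1})=s_\eta^{-1}\ry_\ii(t),\qquad
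\beta\,\ry_\jj(\eta t)=\ry_\jj(t)\,\beta\quad(\jj\sim\ii),
\]
and $\beta$ commutes with the remaining $\ry_\jj(t)$. Let $\Lambda$ be the set of
$l$ with $k<l<k^+$ and $\ii_l\sim\ii$. By equivariance, $f(p')$ is obtained from
$\eta^{a_k}F_b$ by the substitution
\[
t_k\mapsto\eta^{-1},\qquad t_{k^+}\mapsto t_{k^+}-\eta^{-1},\qquad
t_l\mapsto\eta t_l\quad(l\in\Lambda).
\]
Split $F_b$ along the cosets of $A_k^\BZ$. Each part has the form
$H(t_k,t_{k^+})\prod_{l\ne k,k^+}t_l^{n_l}$, with $H$ homogeneous of some degree
$d$. Put $e=a_k+\sum_{l\in\Lambda}n_l$. The exponent of $\Psi_k$ in the
corresponding terms of $\chi_\psi$ is $e-d$. If $d>e$, Lemma
\ref{lem:rank1}(ii) shows that $(t_k+t_{k^+})^{d-e}$ divides $H$. So in all
cases $H$ acquires a pole of order at most $e$ at $\eta=0$. The other factors
contribute $\eta^e$. Hence $f$ is regular.

By Theorem \ref{thm:LLM}, $F_b=\xi_b(\rho_bw_\Ba)$ for a unique $\xi_b$ in
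$D_b(\Ba)^*=D(\Ba)^*$. By uniqueness, $\xi_b=\xi$ does not depend on $b\ll0$.
Therefore $F=\xi(w_\Ba)$.
\end{proof}

\subsection{Stability under raising operators}

\begin{prop}\label{prop:E}
The space $K(\Ba)$ is stable under every $E_\ii$.
\end{prop}
\begin{proof}
Let $\psi\in\CB(\Ba)$, and write $E_\ii\chi_\psi=\sum_{m}c_m\chi_m$ as a
convergent sum. Fix $m_0$ with $c_{m_0}\ne0$. Since $\CB(\Ba)$ is finite by
Proposition \ref{prop:upper}, it suffices to show that $m_0\in\CB(\Ba)$. Fix
$\nu$ with $L(m_0)_\nu\ne0$. By Theorem \ref{thm:HZ}(i), we must show that each
$\SA^\Ba_j(z)$ is polynomial on $L(m_0)_\nu$.

Choose $b$ so small that $\Ba$ and $\nu$ are supported on $\{k>b\}$, and that
$\CM_b$ contains the finitely many $m$ with $c_m\neq0$ and
$\delta(m)\le\delta(m_0)$. Let $k=(i,p)\le b$ have colour $\ii$. Then $t_k$
involves no $\Psi_l$ with $l>b$. By \eqref{eq:E}, \eqref{eq:rho} and
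\eqref{eq:loc}, the part of $\chi_\psi$ supported on $t_k\CM_b$ agrees with
$\sum_mc_m\chi^{>b}_{t_km}$ in depth at most $\delta(t_km_0)$. Each
$\chi^{>b}_{m'}$ is supported on a single coset of $\CM_b$. So the coefficient of
$\chi^{>b}_{t_km_0}$ in $\chi_\psi$ is $c_{m_0}\ne0$.

By Lemma \ref{lem:res} and Theorem \ref{thm:HZ}(ii), $L(t_km_0\Bp)$ descends to
$\Ba\Bp$, for some product $\Bp$ of elements $\Psi_l$ with $l\le b$. Proposition
\ref{prop:loc} identifies $L(t_km_0\Bp)_\nu$ with $L(m_0)_\nu$. By
\eqref{eq:GKLO}, it identifies $\SA_j^{\Ba\Bp}(z)$ with
$(1-zq^{p-2d_i})^{\delta_{ij}}\SA_j^\Ba(z)$. So this last series is polynomial on
$L(m_0)_\nu$. Two different choices of $k$ give coprime scalar factors. Hence
$\SA^\Ba_j(z)$ itself is polynomial.
\end{proof}

\subsection{Main results on truncations}

\begin{theorem}\label{thm:span}
We have $K(\Ba)=R(\Ba)\cong D(\Ba)^*$. In particular,
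$\sum_{\psi\in\CB(\Ba)}e^{\wt\psi}$ is given by \eqref{eq:Dem} for $b\ll0$.
\end{theorem}
\begin{proof}
By multiplicativity and Proposition \ref{prop:upper}, it suffices to prove that
$R(\Psi_k)\subset K(\Psi_k)$. For $k=(i,p)$, put
$k'=(\bar i,p-r^\vee h^\vee)\in\Gamma_0$. By Theorem \ref{thm:HZ}(iii), we have
$\Psi_{k'}^{-1}\in\CB(\Psi_k)$. So $K(\Psi_k)$ contains a nonzero vector of
weight $-\omega_{\ii_{k'}}$ in the simple module $R(\Psi_k)\cong V_{\ii_k}$. This
gives $w_0\omega_{\ii_k}\le-\omega_{\ii_{k'}}$. The map $\ii_k\mapsto\ii_{k'}$ is
a permutation of $J$. Summing over $J$, we see that all these inequalities are
equalities. Thus $K(\Psi_k)$ contains the lowest weight vector. By Proposition
\ref{prop:E}, it is all of $R(\Psi_k)$.
\end{proof}

\begin{lem}\label{lem:strings}
The set $\CB(\Ba)\cup\{0\}$ is stable under $\tilde e_\ii$ and $\tilde f_\ii$.
The kernel of $E_\ii$ on $K(\Ba)$ is spanned by the $\chi_\psi$ with
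$\psi\in\CB(\Ba)$ and $\varepsilon_\ii(\psi)=0$.
\end{lem}
\begin{proof}
(a) Let $\psi\in\CB(\Ba)$, $n=\varepsilon_\ii(\psi)$ and
$\psi'=\tilde e_\ii^{\,n}\psi$. We claim that $\psi'\in\CB(\Ba)$. By
\eqref{eq:E}, each term of $E_\ii^n\chi_\psi$ is $\psi A^{-\nu}$ times a Laurent
monomial in the $t_k$ of colour $\ii$, where $\nu\ge0$ is supported on the other
colours. The terms with $\nu=0$ come from the product in Lemma
\ref{lem:rank1}(iii). On that product, $E_\ii$ acts as the derivation that kills
monomials and sends each $\sigma_l$ to $1$. So these terms add up to
\[
n!\,\psi'\prod_{(k,l)}(\sigma_{l^+}-\sigma_k)/t_{l^+}.
\]
Hence $\psi'$ occurs in $E^n_\ii\chi_\psi$, and no $\psi'A^{\nu'}$ with
$0\ne\nu'\ge0$ occurs. Therefore $\chi_{\psi'}$ appears in the expansion of
$E_\ii^n\chi_\psi\in K(\Ba)$, which proves the claim.

(b) Suppose that $\varepsilon_\ii(\psi)=0$. We claim that $E_\ii\chi_\psi=0$.
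Write $\psi$ as a product of factors $m$, each of the form $Y_k$, $\Psi_k$, or
$\Psi_k^{-1}$ with $\ii_k\ne\ii$. Each $\chi_m$ is killed by $E_\ii$. Indeed, in
the first two cases it has finitely many terms. In the third it is a lowest
weight vector of weight $-\omega_{\ii_k}$, by the proof of Theorem
\ref{thm:span}. So $E_\ii$ kills $\prod\chi_m$. Both $\chi_\psi$ and
$\prod\chi_m-\chi_\psi$ have nonnegative coefficients, so the claim follows from
\eqref{eq:E}.

(c) Let $\CB^0=\{\psi\in\CB(\Ba):\varepsilon_\ii(\psi)=0\}$. By (a), $\CB(\Ba)$
lies in the union of the $\tilde f_\ii$-strings starting in $\CB^0$. By (b), the
$\chi_\psi$ with $\psi\in\CB^0$ are independent highest weight vectors for the
subalgebra $\mathfrak{sl}_2$ at $\ii$, of weights $\varphi_\ii(\psi)$. Hence
\[
|\CB(\Ba)|\le\sum_{\psi\in\CB^0}(\varphi_\ii(\psi)+1)\le\dim R(\Ba)=|\CB(\Ba)|.
\]
Both inequalities are equalities, and this gives both assertions.
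\end{proof}

\begin{theorem}\label{thm:crystal}
Define sets $\CB_k\subset\CM$ by $\CB_k=\{1\}$ for $k\gg0$ and
\[
\CB_k=\big\{\tilde f_{\ii_k}^{\,n}(\Psi_k^{a_k}\psi):
\psi\in\CB_{k+1},\ n\ge0\big\}\setminus\{0\}.
\]
Then $\CB(\Ba)=\CB_k$ for all $k\ll0$.
\end{theorem}
\begin{proof}
Put $\Ba_{\ge k}=\prod_{l\ge k}\Psi_l^{a_l}$ and
$\CB'_k=\CB(\Ba_{\ge k})\cap\CM_{k-1}$. Then $\CB'_k=\CB(\Ba)$ for $k\ll0$, and
$\CB'_k=\{1\}$ for $k\gg0$ since $R(1)=\BC$. We show that the $\CB'_k$ satisfy
the recursion. Let $\ii=\ii_k$. An element of $\CB'_k$ has the form
$\Ba_{\ge k}\prod_{l\ge k}t_l^{n_l}$ with $n_l\ge0$. Its only signs of colour
$\ii$ to the left of $k$ are $n_k$ minus signs at $k^-$.

By Theorem \ref{thm:HZ}(ii), $\Psi_k^{a_k}\CB'_{k+1}\subset\CB'_k$. On $\CB'_k$,
the operator $\tilde f_\ii$ can only multiply by some $t_l$ with $l\ge k$. So
Lemma \ref{lem:strings} gives one inclusion.

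Conversely, let $m\in\CB'_k$ and $m'=\tilde e_\ii^{\,\varepsilon_\ii(m)}m$. Then
$m'\in\CB(\Ba_{\ge k})$, and its exponents $n_l$ lie between $0$ and those of $m$.
So $m'\in\CB'_k$, and $\varepsilon_\ii(m')=0$ forces $n_k=0$. Thus
$\psi=\Psi_k^{-a_k}m'$ lies in $\CM_k$. Since $\rho_ku_k=1$, we have
$\rho_kR(\Ba_{\ge k})=\Psi_k^{a_k}\rho_kR(\Ba_{\ge k+1})$. By \eqref{eq:loc},
\eqref{eq:rho} and Theorem \ref{thm:span},
\[
\chi^{>k}_\psi=\Psi_k^{-a_k}\rho_k\chi_{m'}\in\rho_kK(\Ba_{\ge k+1})
=\mathrm{span}\{\chi^{>k}_{\psi'}:\psi'\in\CB'_{k+1}\}.
\]
Hence $\psi\in\CB'_{k+1}$.
\end{proof}

\section{Cluster monomials and simple modules}\label{sec:cluster}

In this section we describe $\CA$ by double words. We then show that $\rho_b$
carries its cluster monomials to those of the quiver $\Gamma$, up to frozen
factors.

\subsection{Double words}
Let $(\jj_1,\dots,\jj_N)$ be a reduced word for $w_0$. A \emph{double word} is
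obtained by inserting the negative letters $-\jj_N,\dots,-\jj_1$, in this order,
into the sequence of positive letters $(\ii_k)_{k\in\BZ}$. Label each gap between
consecutive letters by $(w,k)$. Here $k$ is the last positive letter on its
left, and $w=s_{\jj_1}\cdots s_{\jj_n}$, where $n$ is the number of negative
letters on its right.

A \emph{chamber} $C$ of colour $\ii$ is an interval between two consecutive
letters $\pm\ii$. Let $\Delta_{w\omega_\ii,w'\omega_\ii}$ be the generalized
minors of \cite{FZ1}, and put
\[
Q_C=Q_{w\omega_\ii}(k):=\Delta_{w\omega_\ii,\omega_\ii}(g_k)\in\CE ,
\]
where $(w,k)$ labels any gap in $C$. This is independent of the gap, by
\eqref{eq:step}. Note that $Q_{\omega_\ii}(k)=\Psi_{k[\ii]}$.

The chambers are the vertices of a quiver, to which each letter contributes. A
letter $\pm\ii$ separates two chambers of colour $\ii$, say $C'$ on the left and
$C''$ on the right. It lies in one chamber $C_\jj$ of each colour $\jj\sim\ii$.
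A positive letter contributes an arrow $C'\to C''$ and half-arrows
$C''\to C_\jj\to C'$. A negative letter contributes the opposite arrows.

We use the following standard local facts \cite{BFZ,SW}.
\begin{itemize}
\item Exchanging neighbouring letters $\ii,-\jj$ with $\ii\ne\jj$ changes
nothing. Neither does a commutation move between letters of the same sign.
\item Exchanging neighbouring letters $\ii,-\ii$ is a mutation at the enclosed
chamber. So is a braid move between letters of the same sign.
\item The exchange relations of these mutations are the identities
\cite[Theorems 1.16--1.17]{FZ1} between generalized minors.
\end{itemize}
By \eqref{eq:step}, there is $\gamma$ with $g_{k-1}\in\gamma U$ and
$g_k\in\gamma\bar s_{\ii_k}U$. So the $Q_C$ satisfy these exchange relations.
For $\ii=\ii_k$ and $ws_\ii>w$, the relation for exchanging $\ii,-\ii$ is the
$QQ$-relation
\begin{equation}\label{eq:QQ}
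Q_{w\omega_\ii}(k-1)\,Q_{ws_\ii\omega_\ii}(k)
-Q_{ws_\ii\omega_\ii}(k-1)\,Q_{w\omega_\ii}(k)
=\prod_{\jj\sim\ii}Q_{w\omega_\jj}(k).
\end{equation}
Thus all double words define the same cluster algebra $\CA$ over $\BZ$, with
cluster variables $X_C$. We match it with \cite{GHL1,GHL2} in \S\ref{ss:GHL}.

\subsection{The word without negative letters}
For a seed with variables $X_C$, put
$\hat y_C=\prod_{C\to C'}X_{C'}\big/\prod_{C'\to C}X_{C'}$. Consider two seeds
whose frozen variables lie in a group of monomials $\CF$. Call them
\emph{$\CF$-equivalent} if they have the same quiver of mutable vertices and the
same $\hat y_C$ at these vertices, and their mutable variables agree up to
factors in $\CF$. The mutation of the $\hat y_C$ depends only on the mutable
quiver \cite[Proposition 3.9]{FZ2}, and
$X_CX_C^*=(1+\hat y_C)\prod_{C'\to C}X_{C'}$. So mutation preserves
$\CF$-equivalence.

The word $(\ii_k)_{k\in\BZ}$ without negative letters gives the seed $\Sigma$
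with quiver $\Gamma$, variables $\Psi_k$, and $\hat y_k=A_k^{-1}$. For
$c\in2N\BZ$, let $S_c=\{k:k^+\le c\}$. Let $\Sigma^c$ be the seed on the full
subquiver $S_c$ of $\Gamma$ with variables $\Psi_k/\Psi_{c[\ii_k]}$.
Hernandez and Leclerc \cite{HL} identified its cluster algebra, through
truncated $q$-characters, with the Grothendieck ring of their category
$\mathscr C^-$. Kashiwara, Kim, Oh and Park \cite{KKOP} proved that its cluster
monomials are simple classes.\footnote{In \cite{KKOP}, $q$ is generic. The
multiplicities in simple $q$-characters are the same for all $q$ that are not
roots of unity, by the comparison with Yangians in \cite{GTL}.} In our notation:
\begin{equation}\label{eq:KKOP}
\text{every cluster monomial of $\Sigma^c$ equals $\chi_m^{S_c}$ for some
dominant $m$.}
\end{equation}
The next consequence is known \cite[\S9.2]{GHL1}. We include the short
deduction.

\begin{lem}\label{lem:fd}
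Every cluster monomial $y$ of $\Sigma$ equals $\chi_\psi$ for some $\psi\in\CM$.
\end{lem}
\begin{proof}
For $c\gg0$, the monomial $y$ is obtained by mutations in $S_c$ and has its
factors there. Restrict $\Sigma$ to $\{k\le c\}$ and freeze the $\Psi_{c[\jj]}$.
Since $\wt A_k=0$, this seed is $\CF_c$-equivalent to $\Sigma^c$. By
\eqref{eq:KKOP} and \eqref{eq:loc}, $y=\chi^{S_c}_\psi$ for some $\psi$. This
$\psi$ is the term of least depth in $y$, so it does not depend on $c$. Now let
$c\to+\infty$.
\end{proof}

\subsection{Specialization of seeds}
Fix $b\in2N\BZ$. For $b\le l\le b+N$, put
$w^{(l)}=s_{\ii_{b+1}}\cdots s_{\ii_l}$ and consider the half-infinite word
\[
(-\ii_l,\dots,-\ii_{b+1},\ \ii_{l+1},\ii_{l+2},\dots).
\]
Its gaps are labelled as before, starting with $(w^{(l)},l)$ at the left end.
Let $\Sigma_l$ consist of its quiver and the elements $\rho_bQ_C$, with the
chambers unbounded on the left declared frozen. Thus $\Sigma_b$ is the part of
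$\Sigma$ with mutable variables $\Psi_k$, $k>b$, and frozen variables
$\Psi_{b[\jj]}$. The sign change in the next proof is a form of the reflection
maps of Shen--Weng \cite{SW}.

\begin{prop}\label{prop:spec}
Each $\Sigma_l$ is $\CF_b$-equivalent to a seed obtained from $\Sigma_b$ by
mutations. Consequently, every cluster monomial of $\Sigma_{b+N}$ equals
$\chi_\psi^{>b}$ for some $\psi\in\CM_b$.
\end{prop}
\begin{proof}
The map $\rho_b$ is multiplicative on the ring generated by the matrix entries
of the $g_k$, $k\ge b$. So it preserves \eqref{eq:QQ} for $k>b$. We have
$\rho_bg_b=h_b$. By \eqref{eq:step} and \eqref{eq:reduced},
$\rho_bg_l\in h_bU\bar w^{(l)}U$. The frozen variables of $\Sigma_l$ are
therefore
\begin{equation}\label{eq:frozen}
\rho_bQ_{w^{(l)}\omega_\jj}(l)=(w^{(l)}\omega_\jj)(h_b)\in\CF_b .
\end{equation}

We argue by induction on $l$. Put $\ii=\ii_l$ and $w=w^{(l-1)}$. In the word of
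$\Sigma_{l-1}$, move the positive letter $\ii_l$ to the front. This is a sequence
of mutations at bounded chambers, and it gives the seed $\Sigma'$ of the word
\[
(\ii_l,\ -\ii_{l-1},\dots,-\ii_{b+1},\ \ii_{l+1},\dots).
\]
This word differs from that of $\Sigma_l$ only in the sign of the first letter.
The gaps after that letter have the same labels, so $\Sigma'$ and $\Sigma_l$ have
the same mutable variables. For the first letter, the chambers $C'$ and $C_\jj$
are frozen. So the mutable quivers agree as well.

The $C_\jj$ carry the same variables $X_\jj=(w\omega_\jj)(h_b)$ in both seeds.
The chamber $C'$ carries $X=(w\omega_\ii)(h_b)$ in $\Sigma'$ and
$\tilde X=(ws_\ii\omega_\ii)(h_b)$ in $\Sigma_l$. Its only mutable neighbour is
$C''$, so only $\hat y_{C''}$ could differ. The first letter contributes to it
\[
X^{-1}\prod_{\jj\sim\ii}X_\jj^{1/2}\ \text{ in }\Sigma',\qquad
\tilde X\prod_{\jj\sim\ii}X_\jj^{-1/2}\ \text{ in }\Sigma_l .
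\]
These are equal, because
$\omega_\ii+s_\ii\omega_\ii=\sum_{\jj\sim\ii}\omega_\jj$. Hence $\Sigma_l$ is
$\CF_b$-equivalent to $\Sigma'$, which completes the induction.

A cluster monomial of $\Sigma_{b+N}$ is therefore $my$, where $m\in\CF_b$ and $y$
is a cluster monomial of $\Sigma_b$. By Lemma \ref{lem:fd}, $y=\chi_\psi$ for
some $\psi$. All terms of $y$ lie in $\CM_b$, so $y=\chi_\psi^{>b}$ by
\eqref{eq:rho}. Finally, $my=\chi^{>b}_{m\psi}$ by \eqref{eq:loc}.
\end{proof}

\subsection{Main result on cluster monomials}

\begin{theorem}\label{thm:monomial}
There is an injective ring homomorphism $\iota\colon\CA\to\CE$ with
$\iota(X_C)=Q_C$ for all chambers of all double words. It sends every cluster
monomial to the $q$-character of a simple module $L(\psi)$, $\psi\in\CM$.
\end{theorem}
\begin{proof}
Take as initial double word the one with $-\ii_N,\dots,-\ii_1$ placed just after
the letter $N$. Let $X$ be a cluster monomial. By the Laurent phenomenon,
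$X=\Phi(X_C)$ for a Laurent polynomial $\Phi$ in finitely many initial
variables.

Take $b\ll0$ in $2N\BZ$. Delete the letters $k\le b+N$ from the initial word,
and give the chambers the values $\rho_bQ_C$. By \eqref{eq:reduced}, the
resulting word comes from that of $\Sigma_{b+N}$ by moving the negative letters
to the right. So we obtain a seed that is mutation equivalent to $\Sigma_{b+N}$.
Its arrows at mutable vertices are those of the initial quiver of $\CA$. For
$b\ll0$, its mutable vertices include the finitely many that are involved in
producing $X$. By Proposition \ref{prop:spec},
\begin{equation}\label{eq:limit}
\Phi(\rho_bQ_C)=\chi^{>b}_{\psi_b}\quad\text{for some }\psi_b\in\CM_b .
\end{equation}
Moreover, any finitely many of the $\rho_bQ_C$ lie in one cluster for $b\ll0$. So
the initial $Q_C$ are algebraically independent.

Suppose that the left side of \eqref{eq:limit} has a nonzero limit in $\CE$ as
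$b\to-\infty$. Then $\psi_b$, its unique term of least depth, is eventually a
constant $\psi$. The limit is then $\lim_b\chi^{>b}_\psi=\chi_\psi$.

This applies first to $X=X_C$, where the limit is $Q_C\ne0$. So each initial
$Q_C$ is a simple $q$-character. In particular it is invertible in $\CE$, and
$(\rho_bQ_C)^{-1}\to Q_C^{-1}$. Hence $X_C\mapsto Q_C$ defines an injective
homomorphism $\iota$. For an arbitrary cluster monomial $X$, the left side of
\eqref{eq:limit} now tends to $\iota(X)\ne0$. So $\iota(X)$ is a simple
$q$-character. The formula $\iota(X_C)=Q_C$ passes to the other double words
through the exchange relations.
\end{proof}

\subsection{Comparison with the construction of Geiss--Hernandez--Leclerc}
\label{ss:GHL}
Inserting $-\ii_k$ just after the letter $k$ creates a vertex $*$. It replaces
the arrow $k^-\to k$ by $k^-\to *\leftarrow k$. It also adds arrows
$*\to k[\jj]\to k$ for $\jj\sim\ii_k$, with $2$-cycles cancelled. Doing this at
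$d_i$ consecutive vertices over a node $i\in I$ is exactly the operation
attached to $s_i$ in \cite[\S3]{GHL1} and \cite[\S3.1]{GHL2}. Their initial
quivers are obtained by performing it along a reduced word for the longest Weyl
group element of $\g$. Replacing each letter $i$ of that word by the $d_i$
colours over $i$ gives a reduced word for $w_0$. So their initial quivers are
quivers of double words, and their cluster algebra is $\CA$.

Their embedding sends the variables of these seeds to the renormalized
$Q$-variables of \cite{FH}. Denote by $Q'_{w\omega_\ii}(k)$ the image of the
variable that $\iota$ sends to $Q_{w\omega_\ii}(k)$. By construction,
$Q'_{\omega_\ii}(k)=\Psi_{k[\ii]}$, and the series $Q'$ and $Q$ are homogeneous of
the same coweight of $\g$. Both families are compatible with the spectral shift
$\tau\colon p\mapsto p+2r^\vee$, and both satisfy \eqref{eq:QQ}.

These properties force $Q'=Q$. Indeed, suppose that equality holds for a prefix
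$w$ of the reduced word, and let $ws_\ii$ be the next prefix. By \eqref{eq:QQ},
\[
\big(Q'_{ws_\ii\omega_\ii}(k)-Q_{ws_\ii\omega_\ii}(k)\big)\big/Q_{w\omega_\ii}(k)
\]
does not depend on $k$, so it is fixed by $\tau$. Since $w\alpha_\ii>0$, it has
the coweight of a nonempty product of the $t_l$. The change of depth under
$\tau$ depends only on the coweight, and it is negative for each $t_l$. So this
series is zero. Hence $\iota$ is the embedding of \cite{GHL1,GHL2}, and Theorem
\ref{thm:monomial} proves their conjecture.

\section{Applications}\label{sec:appli}

We now combine the two preceding sections to determine $K$. We then return to
the classification of simple modules. From now on we identify $\CA$ with its
image under $\iota$.

\subsection{The Grothendieck ring}
The following lemma is an integral version of an observation of Oya \cite{O}.

\begin{lem}\label{lem:minors}
The ring $\BZ[G]$ is generated by the generalized minors.
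\end{lem}
\begin{proof}
This ring is generated by the matrix entries of any faithful representation,
taken in a basis of an admissible lattice \cite{Bo}. Outside type $E_8$, the sum
of the minuscule representations is faithful. Its nonzero entries are minors up
to sign.

In type $E_8$, use the adjoint representation in a Chevalley basis. The entries
$(ge_\beta)_\alpha$ between root vectors are minors up to sign. Every basis
vector has the form $\pm[e_\beta,e_{\beta'}]$, and the Cartan component of
$g[e_\beta,e_{\beta'}]$ is
$\sum_\alpha(ge_\beta)_\alpha(ge_{\beta'})_{-\alpha}[e_\alpha,e_{-\alpha}]$. The
remaining entries are $(gh)_\alpha=\pm(h,g^{-1}e_{-\alpha})$, with $h$ in the
Cartan subalgebra and $(\,,)$ the normalized invariant form. They are covered by
the same argument for $g^{-1}$, whose entries between root vectors are, up to
sign and order, those of $g$.
\end{proof}

\begin{theorem}\label{thm:ring}
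We have $\CA=K$, and this ring is isomorphic to
$\BZ[G]\otimes K_0(\mathscr C_\BZ)$.
\end{theorem}
\begin{proof}
\emph{Step 1: frames.} Let $b\in N\BZ$. By \eqref{eq:reduced} and
\eqref{eq:step}, there is a unique $\gamma^{(b)}\in g_bU$ with
\[
g_kU=\gamma^{(b)}\bar s_{\ii_{b+1}}\cdots\bar s_{\ii_k}U\qquad(b\le k\le b+N).
\]
(In simply-laced type, compare the Wronskians of \cite[\S10]{GHL1}.) Take a
double word whose negative letters lie in the block $(b,b+N]$. The chambers
meeting the block then carry generalized minors of $\gamma^{(b)}$. We may also
apply commutation and braid moves to the positive letters of the block. By
\cite[Theorems 1.16--1.17]{FZ1}, the mutated variables are again the minors
prescribed by the new word. Any Weyl group element is a prefix of a reduced word
for $w_0$. So every generalized minor of $\gamma^{(b)}$ is a cluster variable.
By Lemma \ref{lem:minors}, $\gamma^{(b)}\in G(\CA)$. In particular, all vectors
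$g_kv_\jj$ have coordinates in $\CA$.

Put $\gamma_k=\gamma^{(0)}\bar s_{\ii_1}\cdots\bar s_{\ii_k}$ for $0\le k\le N$.
By \eqref{eq:step}, there are unique $z_k\in\CE$ such that the recursions
\[
\gamma_k=\gamma_{k-1}\rx_{\ii_k}(z_k)\bar s_{\ii_k}\quad(k>N),\qquad
\gamma_{k-1}=\gamma_k\rx_{\ii_k}(z_k)\bar s_{\ii_k}^{-1}\quad(k\le0)
\]
give $\gamma_kU=g_kU$ for all $k$. Up to sign, $z_k$ is a coordinate of
$\gamma_{k-1}^{-1}g_kv_{\ii_k}$ in the first case, and of
$\gamma_k^{-1}g_{k-1}v_{\ii_k}$ in the second. By induction, $z_k\in\CA$.
Evaluation at $(\gamma^{(0)},(z_k))$ thus gives a homomorphism
\[
\theta\colon\mathcal R:=\BZ[G]\otimes\BZ[Z_k:k\le0\text{ or }k>N]
\longrightarrow\CA .
\]
Since $g_kv_\jj=\gamma_kv_\jj$, every $R(\Ba)$ lies in $\BC\,\theta(\mathcal R)$.
By Theorem \ref{thm:monomial} and Proposition \ref{prop:upper},
\begin{equation}\label{eq:chain}
\theta(\mathcal R)\subset\CA\subset K\subset\CE\cap\BC\,\theta(\mathcal R).
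\end{equation}

\emph{Step 2: the map $\mathcal R\otimes\Bbbk\to\CE_\Bbbk$ is injective for every
algebraically closed field $\Bbbk$.} A nonzero element $f$ is a function on
$\mathcal X=G\times\mathbb A^{c-b-N}$, involving only the $Z_k$ with $b<k\le c$.
Here we take $b\le0$ in $N\BZ$ and $c\ge N$. The construction of Step 1 computes
$\gamma^{(0)}$ and these $z_k$ from $u_b$, the $\Psi_{b[\jj]}$, and the $\Psi_k$
with $b<k\le c$. So it defines a morphism
$U^-\times\mathbb G_m^{|J|+c-b}\to\mathcal X$.

This morphism is injective on $\Bbbk$-points. Indeed, the image point determines
the cosets $g_kU$ for $b\le k\le c$, and these determine $u_k$ and $h_k$. Both
varieties are irreducible of dimension $N+|J|+c-b$, so the morphism is dominant.
Hence $f$ pulls back to a nonzero function $f'$, and $\theta(f)=f'(u_b,\Psi)$.
The $t_k$ with $k\le b$ are independent of $\CM_b$. The products
$\ry_{\ii_{b-N+1}}(t_{b-N+1})\cdots\ry_{\ii_b}(t_b)$ are dense in $U^-$, by
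\eqref{eq:reduced}. Therefore $\theta(f)\ne0$.

\emph{Step 3: conclusion.} By Step 2 in characteristic zero, $\theta$ is
injective. Let $\chi\in\CE\cap\BC\,\theta(\mathcal R)$. Then $n\chi=\theta(f)$
for some $n\ge1$ and $f\in\mathcal R$. If a prime $p$ divides $n$, Step 2 in
characteristic $p$ shows that $p$ divides $f$. Hence $\chi\in\theta(\mathcal R)$,
and all inclusions in \eqref{eq:chain} are equalities.

It remains to identify $\BZ[z_k]$. Let $G$ act on $K\otimes\BC$ by left
translation on the factor $\BC[G]$. The invariants are $\BC[z_k]$, and each
$R(\Ba)$ is a submodule, dual to $D(\Ba)$. By semisimplicity, the invariants are
spanned by those of the $R(\Ba)$. By Lemma \ref{lem:strings}, these are spanned by
the $\chi_\psi$ with $\wt\psi=0$ and all $\varepsilon_\ii(\psi)=0$, that is, with
$\psi$ dominant. Intersecting with $K$ gives $\BZ[z_k]=K_0(\mathscr C_\BZ)$.
\end{proof}

The square of a cluster monomial is again a cluster monomial. So Theorems
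\ref{thm:monomial} and \ref{thm:ring} give the following.

\begin{cor}
In every type, the Grothendieck ring of $\mathcal O^{\mathrm{sh,f}}_\BZ$ is the
cluster algebra of Geiss--Hernandez--Leclerc, and every cluster monomial is the
class of a real simple module. In particular, all $Q$-variables are
$q$-characters of simple modules, as conjectured in \cite{FH}.
\end{cor}

\subsection{Classification for arbitrary parameters}
The set $I\times\BC^\times$ is the disjoint union of the classes
$\{(i,\zeta q^p):(i,p)\in\Gamma_0\}$, for $\zeta\in\BC^\times/q^{2\BZ}$. Up to a
constant, every $\ell$-weight factors accordingly as
$\psi=\prod_\zeta\psi^{(\zeta)}$. A spectral shift makes each factor integral,
and constants do not affect descent. So the next result, together with Theorem
\ref{thm:crystal}, decides descent for all simple modules and all truncations.

\begin{prop}
$L(\psi)$ descends to $\Ba$ if and only if $L(\psi^{(\zeta)})$ descends to
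$\Ba^{(\zeta)}$ for every $\zeta$.
\end{prop}
\begin{proof}
Sufficiency follows from Theorem \ref{thm:HZ}(ii). Conversely, suppose that
$L(\psi)$ descends to $\Ba$. Then $\psi/\Ba$ is, up to a constant, a product of
elements $t_{j,\eta}$. Each of these involves only the class of $(j,\eta)$.

Let $L(\psi^{(\zeta)})_\nu\ne0$. By Lemma \ref{lem:rank1}(i), $\nu$ is supported
on the class $\zeta$. So Proposition \ref{prop:loc} identifies this space with
$L(\psi)_\nu$. Therefore $\SA_j^{\Ba^{(\zeta)}}(z)$ becomes polynomial on it after
multiplication by factors $1-\eta z$ with $(j,\eta)$ outside the class $\zeta$.

By \cite[\S3.1 and Proposition 5.2]{HZ}, the same series is its polynomial top
eigenvalue times $T(zq_j^{-2})T(z)^{-1}$. Here $T(z)$ is a polynomial operator
whose only eigenvalue is $\prod_\eta(1-\eta z)^{\nu_{j,\eta}}$. So the series also
becomes polynomial after multiplication by $\det T(z)$, whose factors belong to
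the class $\zeta$. The two multipliers are coprime, so the series is polynomial.
Now apply Theorem \ref{thm:HZ}(i).
\end{proof}

In simply-laced type, $\CB(\Ba\Ba')=\CB(\Ba)\CB(\Ba')$ by \cite{KTWWY,VV}. This
product rule fails in general, so it cannot replace the recursion of Theorem
\ref{thm:crystal}.

\begin{example}
Let $\g$ be of type $B_2$, with $d_1=2$, $d_2=1$ and $p$ even. Then
\begin{align*}
t_{(1,p)}&=\Psi_{(1,p-4)}^{-1}\Psi_{(1,p)}^{-1}\Psi_{(2,p-2)},\\
t_{(2,p)}&=\Psi_{(2,p-2)}^{-1}\Psi_{(2,p)}^{-1}\Psi_{(1,p-2)}\Psi_{(1,p)}.
\end{align*}
The set $\CB(\Psi_{(2,0)})$ consists of $\Psi_{(2,0)}$ multiplied by each of
\begin{gather*}
1,\quad t_{(2,0)},\quad t_{(2,0)}t_{(1,0)},\quad t_{(2,0)}t_{(1,-2)},\\
t_{(2,0)}t_{(1,0)}t_{(1,-2)},\quad t_{(2,0)}t_{(1,0)}t_{(1,-2)}t_{(2,-4)}.
\end{gather*}
Let $\Ba=\Psi_{(2,0)}\Psi_{(2,-2)}$. Multiply the fourth element by
$\Psi_{(2,-2)}$ and apply $\tilde f$ for the colour over the node $2$. This gives
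\[
\Ba\,t_{(2,0)}t_{(1,-2)}t_{(2,-4)}
=\Psi_{(2,-6)}^{-1}\Psi_{(1,-4)}\Psi_{(1,0)}\in\CB(\Ba).
\]
In $\CB(\Psi_{(2,0)})\,\CB(\Psi_{(2,-2)})$, however, $t_{(2,-4)}$ never occurs
without $t_{(1,0)}$. For comparison, the parameters that \cite[Theorem 5.4]{HZ}
attaches to this simple module are all divisible by
$\Psi_{(2,0)}\Psi_{(1,-4)}\Psi_{(1,0)}$.
\end{example}

\end{document}
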